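\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rHH}{\mathsf{HH}}
\newcommand{\per}{\mathsf{Perf}\,}
\newcommand{\op}{\mathsf{op}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\str}{\mathsf{str}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}

\title{Noether's formula for Calabi-Yau DG algebras of dimension two}
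\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

\subsection{Noncommutative symplectic surfaces}
The ground field in this paper is $\C$. A smooth projective surface with trivial canonical bundle is either a K3 surface or an abelian surface. The numerical part of this classification rests on Noether's formula $c_2=12\chi(\cO)$, which for such a surface reads
\begin{equation}\label{noether}
b_2+4b_1=22.
\end{equation}

These surfaces have noncommutative relatives. Call a DG algebra $A$ a {\it CY2 algebra} if it is smooth and proper, the bimodule $A^*$ is quasi-isomorphic to $A[2]$, and $A$ is connected in the sense that $\rHH^0(A)=\C$ and $\rHH^i(A)=0$ for $i<0$. The categories $\per A$ of this kind include the derived categories of twisted K3 and abelian surfaces. They also include the Kuznetsov components of cubic fourfolds, of even-dimensional Gushel-Mukai varieties and of Debarre-Voisin varieties \cite{Ku,MS,Pe}.

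Much of the interest in these categories comes from Mukai's observation \cite{Mu} that moduli spaces of simple objects in them are holomorphic symplectic. Very few compact holomorphic symplectic manifolds are known, and CY2 algebras are a natural place to look for new ones. So far, every example has had the Hochschild homology of a K3 or an abelian surface. When the smooth compact moduli spaces have been identified, they have been deformations of moduli spaces of sheaves on such a surface \cite{BLM,PPZ}. These facts are established one family at a time, by computing on an ambient variety or by specializing to an actual surface. It is a basic question about CY2 algebras whether other numerical types can occur; see \cite{MS} and \cite[Section 6]{Pe} for the known examples.

\subsection{Looking for the Todd class}
Noether's formula is the Hirzebruch-Riemann-Roch (HRR) theorem for the structure sheaf, and the number $12$ in it is a denominator of the Todd class. There is an HRR theorem for proper DG algebras, due to D.~Shklyarov \cite{Sh}. It computes the Euler form by means of a pairing on Hochschild homology. As Shklyarov points out, it contains no Todd class, so it has no visible source for a constant such as $12$ or $22$.

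We show that (\ref{noether}) nevertheless follows from his theorem, once that theorem is applied to the universal family over a moduli space. The moduli spaces we need are the following.

A {\it compact moduli space} for $A$ is a connected smooth proper algebraic space $M$ of positive dimension with a family $E$ of perfect $A$-modules, possibly twisted by a Brauer class, such that for all closed points $x,x'\in M$:

\medskip

(M1) $\Ext^i(E_x,E_{x'})=0$ for $i<0$, and $\Hom(E_x,E_{x'})$ is $\C$ if $x=x'$ and $0$ otherwise;

(M2) the Kodaira-Spencer map $T_xM\to\Ext^1(E_x,E_x)$ is bijective.

\medskip

\noindent These are the properties of a smooth proper moduli space of stable objects, for any of the usual notions of stability. The dimension of $M$ is even; we denote it by $2n$.

\subsection{Main results}
The first result is Noether's formula, together with the classification it leads to. We do not assume that $\per A$ is embedded in the derived category of a variety, or that it deforms to anything commutative.

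\medskip

\begin{quote}
{\bf Theorem 1.} \emph{Let $A$ be a CY2 algebra which has a compact moduli space. Then
$$
\dim\rHH^2(A)+4\dim\rHH^1(A)=22.
$$
Moreover, the graded algebra $\rHH^\bullet(A)$ is isomorphic to the cohomology algebra of a K3 surface or of an abelian surface.}
\end{quote}

\medskip

We will say that $A$ is of {\it K3 type} or of {\it abelian type}, accordingly. The next theorem determines the cohomology of all the moduli spaces. In it, $S^{[n]}$ is the Hilbert scheme of $n$ points on a surface $S$.

\medskip

\begin{quote}
{\bf Theorem 2.} \emph{Let $M$ be a compact moduli space of dimension $2n\geq4$ for a CY2 algebra $A$. If $A$ is of K3 type, put $M'=S^{[n]}$ for a K3 surface $S$. If $A$ is of abelian type, put $M'=\mathrm{Pic}^0(S)\times S^{[n-1]}$ for an abelian surface $S$. Then there is an isomorphism of algebras
$$
\rH^\bullet(M,\C)\simeq\rH^\bullet(M',\C)
$$
which preserves the Hodge bigrading and the Chern classes. The spaces $M$ and $M'$ have the same Hodge numbers and the same Chern numbers.}
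\end{quote}

\medskip

Thus no CY2 algebra, known or unknown, has a compact moduli space with new Betti numbers. In particular, an irreducible symplectic manifold of dimension at least $4$ which arises in this way has $b_2=23$.

The hypothesis of Theorem 1 holds in the setting in which moduli spaces are usually constructed. The terms in the next statement are recalled in Section \ref{stab}.

\medskip

\begin{quote}
{\bf Theorem 3.} \emph{Let $A$ be a CY2 algebra such that $\per A$ admits a generic Bridgeland stability condition with proper moduli. Then $A$ has a compact moduli space. Hence $A$ is of K3 type or of abelian type.}
\end{quote}

\medskip

Here is the idea of the proofs. The symplectic form of $M$ has a dual Lefschetz operator $\Lambda$ on $\rH^\bullet(M,\C)$. The HRR theorem gives a closed formula for $\Lambda$ on the characteristic classes of $E$ (Theorem \ref{cutjoin}). The only ingredients of this formula are the Frobenius algebra $\rHH^\bullet(A)$ and the Euler class of the modules $E_x$. By Hodge theory, $\Lambda$ commutes with its complex conjugate. We evaluate the commutator on one class of type $(4,2)$. The result is $\dim\rHH^2(A)+4\dim\rHH^1(A)-22$ times a non-zero class.

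Two limitations should be stated. We do not know whether Theorem 1 holds for a CY2 algebra with no compact moduli space. Also, Theorem 2 is a statement about cohomology, and we do not prove that $M$ is a deformation of $M'$.

\subsection{Relation to other work}
The form of the HRR theorem that we use is known as the Cardy condition. Over a field it is proved in \cite{CW} for varieties and in \cite{PV} for DG categories. The practice of treating $T_M[-1]$ as a vector space, and Hodge cohomology classes as polynomials on it, is taken from M.~Kapranov \cite{Kap}. The expression of the symplectic form through the Atiyah class is studied in \cite{KM}. Proposition \ref{diag}, on the class of the diagonal, is E.~Markman's theorem \cite{Ma1} in the case of sheaves on a surface. The appendix adapts his argument.

For sheaves on a K3 surface, the universality of tautological integrals is due to Markman \cite{Ma2} and G.~Oberdieck \cite{Ob2}, and is proved by deformation and monodromy arguments. Oberdieck \cite{Ob1} also expressed the dual Lefschetz operators of $S^{[n]}$ through Nakajima operators. In those works the surface is given, so its Euler number is an input.

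Our formula for $\Lambda$ has the shape of the cut-and-join operator \cite{GJ}. The commutator calculation resembles the derivation of the critical dimension of the string from the closure of the Lorentz algebra \cite{GGRT}. Neither analogy is used in the proofs.

\medskip
\section{The HRR theorem in families}

\subsection{Families and traces}
All functors are derived. Let $X$ be a smooth algebraic space or a $\mu_r$-gerbe over one. A {\it family} on $X$ is a perfect $A\otimes\cO_X$-module. A twisted family on $M$ is a family on a $\mu_r$-gerbe over $M$. The gerbe has the same rational cohomology and the same Hodge cohomology as $M$, and we denote it by the same letter.

We write identities between morphisms in the symmetric monoidal category $D(X)$ in terms of elements. Variables are treated as even, and the general case is recovered by the Koszul sign rule.

Fix a CY2 algebra $A$ and put
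$$
\sH=\rHH^\bullet(A),\qquad V=\rHH_\bullet(A),\qquad b_i=\dim\sH^i.
$$
Thus $\sH$ is a graded commutative algebra and $V$ is a module over it. For a family $E$ let $\cA_E=\RHom_A(E,E)$. This is an algebra in $D(X)$. Every $h\in\sH$ is an endomorphism of the identity functor, so it defines a central element of $\cA_E$, which we also call $h$.

Viewing an endomorphism as a Hochschild chain of length zero gives the boundary-bulk map
$$
\tau_E:\cA_E\to V\otimes\cO_X
$$
(see \cite[Section 1]{PV}). It is $\sH$-linear and vanishes on commutators, and $\tau_E(1)$ is the Euler class of $E$.

Choose an isomorphism $A[2]\simeq A^*$. It induces an isomorphism of $\sH$-modules
\begin{equation}\label{cy}
\sH[2]\simeq V^*.
\end{equation}
Composing $\tau_E$ with the functional that corresponds to $1\in\sH$, we get a trace
$$
\tr:\cA_E\to\cO_X[-2].
$$
The functional that corresponds to $h$ gives $a\mapsto\tr(ha)$. The pairing $\tr(ab)$ on $\cA_E$ is the pairing of Serre duality, so it is perfect.

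\subsection{The Cardy condition}

\begin{proposition}\label{cardy}
There is a linear form $\int:\sH^4\to\C$ with the following properties. The pairing $\int hh'$ on $\sH$ is non-degenerate. Let $\sum_ih_i\otimes h^i$ be the inverse tensor, so that $\sum_i(\int hh_i)h^i=h$. Then for any families $E,F$ on $X$
\begin{equation}\label{cardyeq}
\str_{\RHom_A(E,F)}(x\mapsto bxa)=\sum_i\tr(ah_i)\,\tr(h^ib)
\end{equation}
as morphisms $\cA_E\otimes\cA_F\to\cO_X$ in $D(X)$.
\end{proposition}

To prove this, recall that the pairing of \cite{Sh} on $V\simeq\rHH_\bullet(A^\op)$ is the composition of the K\"unneth map with the map induced by the functor $\RHom_A$ on Hochschild complexes. Perform this construction over $\cO(U)$ for every affine $U$ \'etale over $X$. It is functorial in $U$, and it produces the $\cO(U)$-linear extension of the pairing on $V$.

The construction sends two chains $b$, $a$ of length zero to the chain of length zero given by the operator $x\mapsto bxa$. The class of the latter chain in $\cO(U)$ is its supertrace. Therefore the left-hand side of (\ref{cardyeq}) is the pairing of $\tau_F(b)$ with $\tau_E(a)$. By (\ref{cy}), the pairing on $V$ is a tensor $\kappa=\sum_ih_i\otimes h^i$ of degree $4$ in $\sH\otimes\sH$. This gives (\ref{cardyeq}).

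By \cite[Section 6.1]{Sh}, the pairing is non-degenerate and its inverse is the Euler class of the diagonal bimodule. The elements $h\otimes1$ and $1\otimes h$ of $\rHH^\bullet(A^\op\otimes A)$ act on the diagonal bimodule by the same endomorphism, namely $h$. The boundary-bulk map is linear over Hochschild cohomology, so they also act in the same way on its Euler class. It follows that $(h\otimes1)\kappa=(1\otimes h)\kappa$. Hence $\kappa$ defines an isomorphism of $\sH$-modules from the dual of $\sH$ to $\sH$. The preimage of $1$ is the required form $\int$.

\medskip

In particular, $\sH$ lives in degrees $0,\ldots,4$ and $b_i=b_{4-i}$. Let $\omega\in\sH^4$ be the element with $\int\omega=1$. Choose bases $\xi_a$ of $\sH^1$ and $\eta^a$ of $\sH^3$ with $\int\eta^a\xi_{a'}=\delta_{aa'}$, and dual bases $w_s$, $w^s$ of $\sH^2$. Then
\begin{equation}\label{kappa}
\sum_ih_i\otimes h^i=1\otimes\omega+\omega\otimes1+\sum_sw_s\otimes w^s+\sum_a(\xi_a\otimes\eta^a-\eta^a\otimes\xi_a).
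\end{equation}

\medskip
\section{Tautological classes}

\subsection{The Atiyah class}\label{atiyah}
Fix a compact moduli space $(M,E)$, and put $\cA=\cA_E$ and $\g=T_M[-1]$. The Hodge decomposition holds for smooth proper algebraic spaces \cite[Section 5]{De}, and we use it to identify
$$
\rH^\bullet(M,\C)=\bigoplus_{p,q}\rH^{p,q},\qquad \rH^{p,q}=\rH^q(M,\Omega^p_M)=\Hom(\Sym^p\g,\cO_M[q-p]).
$$
So a class of type $(p,q)$ is a polynomial of degree $p$ on $\g$, and the cup product is the product of polynomials.

The Atiyah class of $E$ is a morphism $j:\g\to\cA$. We scale Atiyah classes by the constant that makes the supertrace of their exponential equal to the topological Chern character. Up to this constant, $j$ induces the Kodaira-Spencer map in degree $1$. For $h\in\sH^d$ and $k\geq0$ define the {\it tautological class}
$$
t_k(h)\in\rH^{k,\,k+d-2},\qquad t_k(h)(x)=\tr\bigl(h\,j(x)^k\bigr).
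$$
It vanishes if $k+d<2$.

Some of these classes get their own names. We put
$$
\sigma=t_2(1)\in\rH^{2,0},\qquad y=t_0(\omega)\in\rH^{0,2},
$$
and we define $v\in\sH^2$ and $N\in\C$ by
$$
t_0(w)=\int vw\quad(w\in\sH^2),\qquad N=\int v^2.
$$
By (M2) and Serre duality, $\sigma$ is a symplectic form. Hence $\dim M=2n$. Formula (\ref{cardyeq}) with $a=b=1$ says that $N$ is the rank of $\cA$:
$$
N=2-2n.
$$

Suppose that $n=1$. Then $M$ is a K3 or an abelian surface, and $\RHom(E_x,E_{x'})=0$ for $x\neq x'$. By the usual criterion \cite{Br1}, $E$ defines a fully faithful functor from a twisted derived category of $M$ to $\per A$. This functor is an equivalence, because a connected Calabi-Yau category has no non-trivial semiorthogonal decompositions \cite{Ku}. A twisted K3 or abelian surface has smooth projective moduli spaces of stable sheaves of dimension greater than $2$ \cite{Yo}. So it suffices to prove Theorem 1 for $n\geq2$. {\it Until the end of Section \ref{cohom} we assume that $n\geq2$, that is, $N\neq0$.}

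Let $K=\RHom_A(p_1^*E,p_2^*E)$, a perfect complex on $M\times M$. Its Atiyah class is the left multiplication by $p_2^*j$ minus the right multiplication by $p_1^*j$. By Proposition \ref{cardy}, $\ch(K)$ is equal to
\begin{equation}\label{theta}
\Theta=\sum_{k,l}\sum_i\frac{(-1)^k}{k!\,l!}\,t_k(h_i)\otimes t_l(h^i).
\end{equation}
In particular $t_1(v)=c_1(K|_{x\times M})$, so the class $\lambda=t_1(v)/N\in\Hom(\g,\cO_M)$ is rational.

{\it From now on we replace $j$ by $j-\lambda\cdot1$}, and we define $t_k(h)$ and $\Theta$ using the new $j$. The Kodaira-Spencer map, $\sigma$, $y$ and $v$ do not change. We now have
\begin{equation}\label{norm}
t_1(v)=0,\qquad\Theta=e^{\lambda\otimes1-1\otimes\lambda}\,\ch(K).
\end{equation}
Thus $\Theta$ is still a rational class. Its restriction to the diagonal is $\ch(\cA)=2-\ch(T_M)$.

Let $\sum x_\beta\otimes x^\beta$ be the tensor inverse to the pairing $\tr(ab)$ on $\cA$. Let $\sum e_\alpha\otimes e^\alpha$ be the tensor inverse to the pairing $\tr(j(x)j(x'))$ on $\g$.

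\begin{lemma}\label{split}
The morphism $(1,j,v):\cO_M\oplus\g\oplus\cO_M[-2]\to\cA$ is an isomorphism in $D(M)$. The summand $\g$ is orthogonal to the other two, and
\begin{equation}\label{casimir}
\sum j(e_\alpha)\otimes j(e^\alpha)=\sum x_\beta\otimes x^\beta+\frac1N\,(y\cdot1\otimes1-1\otimes v-v\otimes1).
\end{equation}
\end{lemma}

Indeed, the morphism is an isomorphism on every fiber: in degree $0$ by (M1), in degree $1$ by (M2), and in degree $2$ because $\tr(v)=N\neq0$. The orthogonality is expressed by the equalities $t_1(1)=t_1(v)=0$. Finally, $\tr(1)=0$, $\tr(v)=N$ and $\tr(v^2)=Ny$. So the inverse tensor on the span of $1$ and $v$ is $\frac1N(1\otimes v+v\otimes1-y\cdot1\otimes1)$.

\subsection{The class of the diagonal}
The next statement is proved in Appendix \ref{app}.

\begin{proposition}\label{diag}
Let $c_m\in\rH^{2m}(M\times M,\Q)$ be the Chern classes that correspond to the Chern character $-\Theta$. Then $c_{2n-1}=0$, and $c_{2n}$ is the class of the diagonal.
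\end{proposition}

Collect the tautological classes into the map
$$
u:\sH\to\rH^\bullet(M,\C),\qquad u(h)=\sum_k\frac{t_k(h)}{k!}.
$$

\begin{corollary}\label{gen}
\emph{(1)} The tautological classes generate the algebra $\rH^\bullet(M,\C)$.

\emph{(2)} The class $y$ is not zero.

\emph{(3)} The map $u$ is injective.

\emph{(4)} Complex conjugation maps $u(\sH^d)$ onto $u(\sH^{4-d})$.
\end{corollary}

Part (1) holds because the K\"unneth factors of the diagonal span $\rH^\bullet(M,\C)$.

For (2), project $\rH^\bullet(M\times M,\C)$ onto its quotient algebra $\rH^{\bullet,0}\otimes\rH^{0,\bullet}$. By (\ref{kappa}) and (\ref{theta}), the image of $\Theta$ is
$$
N-D+\tfrac12\,\sigma\otimes y,\qquad D=\sum_at_1(\xi_a)\otimes t_0(\eta^a).
$$
Suppose $y=0$. Then the image of $c_m$ is $D^m/m!$ for all $m$. Since $c_{2n-1}=0$, the image of $c_{2n}$ is zero. This is impossible, since the diagonal has a non-zero component in $\rH^{2n,0}\otimes\rH^{0,2n}$.

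For (3), let $h$ be a homogeneous element with $u(h)=0$. By Lemma \ref{split}, its image in $\cA$ has the form $f\cdot1+j(x)+f'\cdot v$ with $f,f'\in\rH^{0,\bullet}$ and $x\in\Hom^\bullet(\cO_M,\g)$. The equality $t_0(h)=0$ gives $f'=0$, and $t_1(h)=0$ gives $x=0$. Then $f\sigma=t_2(h)=0$, so $f=0$. Hence $h$ lies in the kernel of the homomorphism $\sH\to\Hom^\bullet(\cO_M,\cA)$. This kernel is a graded ideal, and every non-zero graded ideal of $\sH$ contains $\omega$. By (2), the kernel is zero.

For (4), note that by (3) and (\ref{theta}) the space $u(\sH)$ is the smallest subspace $W$ such that $\Theta\in\rH^\bullet(M,\C)\otimes W$. As $\Theta$ is real, $u(\sH)$ is stable under conjugation. It remains to observe that $u(\sH^d)$ is the part of $u(\sH)$ on which $q-p=d-2$.

\subsection{Computing the dual Lefschetz operator}
The class $\sigma$ is a non-degenerate quadratic form on $\g$. Let $\Lambda$ be its Laplace operator, and $\Gamma$ the pairing of gradients:
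$$
\Lambda f=\sum\partial_{e_\alpha}\partial_{e^\alpha}f,\qquad\Gamma(f,f')=\sum\partial_{e_\alpha}f\cdot\partial_{e^\alpha}f'.
$$
In ordinary terms, $\Lambda:\rH^{p,q}\to\rH^{p-2,q}$ is a multiple of the contraction with the bivector $\sigma^{-1}$. It is linear over $\rH^{0,\bullet}$. The pairing $\Gamma$ is a derivation in each argument, and
\begin{equation}\label{leibniz}
\Lambda(ff')=\Lambda(f)f'+f\Lambda(f')+2\Gamma(f,f').
\end{equation}
The rank of $\g$ is $-2n=N-2$, and $\Gamma(\sigma,f)=2pf$ for $f\in\rH^{p,q}$. Hence
\begin{equation}\label{sl2}
\Lambda\sigma=2N-4,\qquad\Lambda(\sigma^2)=4N\sigma,\qquad[\Lambda,\sigma]=4(p-n)\ \text{ on }\rH^{p,q}.
\end{equation}
For an operator $\Phi$ on $\rH^\bullet(M,\C)$ we write $\overline\Phi$ for the operator $f\mapsto\overline{\Phi(\bar f)}$.

\begin{lemma}\label{commute}
The operators $\Lambda$ and $\overline\Lambda$ commute.
\end{lemma}

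Indeed, by (\ref{sl2}) the operators $\bar\sigma$, $q-n$, $-\overline\Lambda/4$ form an $\mathfrak{sl}_2$-triple. The operator $\Lambda$ commutes with the first two of them. So it is a highest weight vector of weight zero in the finite dimensional $\mathfrak{sl}_2$-module $\mathrm{End}(\rH^\bullet(M,\C))$. Such a vector is invariant.

\medskip

Together with (\ref{leibniz}), the following formulas describe $\Lambda$ on all of $\rH^\bullet(M,\C)$.

\begin{theorem}\label{cutjoin}
For $h,h'\in\sH$ one has
\begin{equation}\label{cut}
\begin{split}
\Lambda t_k(h)={}&k\sum_{l+m=k-2}\ \sum_it_l(hh_i)\,t_m(h^i)\\
&+\frac{k(k-1)}N\bigl(y\,t_{k-2}(h)-2t_{k-2}(vh)\bigr),
\end{split}
\end{equation}
\begin{equation}\label{join}
\begin{split}
\Gamma(t_k(h),t_l(h'))={}&kl\,t_{k+l-2}(hh')+\frac{kl}N\Bigl(y\,t_{k-1}(h)t_{l-1}(h')\\
&-t_{k-1}(vh)t_{l-1}(h')-t_{k-1}(h)t_{l-1}(vh')\Bigr).
\end{split}
\end{equation}
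\end{theorem}

Let us prove the theorem. We omit $j$ from the notation, so that $t_k(h)(x)=\tr(hx^k)$. The trace is cyclic and $h$ is central. Therefore
$$
\Gamma(t_k(h),t_l(h'))=kl\sum\tr(hx^{k-1}e_\alpha)\,\tr(e^\alpha h'x^{l-1}).
$$
Substitute (\ref{casimir}). Since $\sum\tr(ax_\beta)\tr(x^\beta b)=\tr(ab)$, we obtain (\ref{join}).

Next, put $T_{lm}=\sum\tr(hx^le_\alpha x^me^\alpha)$, and note that $T_{lm}=T_{ml}$. To apply $\Lambda$ to $t_k(h)$ we choose an ordered pair of factors in $x^k$ and replace them by $e_\alpha$ and $e^\alpha$. If $l+m=k-2$, there are $2(l+1)$ ordered pairs with exactly $m$ factors between them. Hence
$$
\Lambda t_k(h)=\sum_{l+m=k-2}2(l+1)T_{lm}=k\sum_{l+m=k-2}T_{lm}.
$$
Substitute (\ref{casimir}) again. The expression $\sum\tr(ax_\beta bx^\beta)$ is the supertrace of the operator $z\mapsto bza$ on $\cA$, and Proposition \ref{cardy} computes it. We get
$$
T_{lm}=\sum_it_l(hh_i)\,t_m(h^i)+\frac1N\bigl(y\,t_{k-2}(h)-2t_{k-2}(vh)\bigr).
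$$
Summation over the $k-1$ pairs $(l,m)$ gives (\ref{cut}).

\medskip
\section{Noether's formula}

\subsection{Computing the commutator}
In this section we prove the first assertion of Theorem 1.

\begin{theorem}\label{main}
One has $b_2+4b_1=22$.
\end{theorem}

We will apply Lemma \ref{commute} to the class $t_4(1)\in\rH^{4,2}$. The calculation involves five classes of type $(2,2)$. They are $\sigma y$, $t_2(v)$ and
$$
Q=\sum_st_1(w_s)t_1(w^s),\qquad S_1=\sum_at_2(\xi_a)t_0(\eta^a),\qquad S_2=\sum_at_1(\xi_a)t_1(\eta^a).
$$
It also involves the class $P=\sum_at_0(v\xi_a)t_0(\eta^a)$ of type $(0,2)$.

\begin{lemma}\label{conj}
The classes $\sigma y$, $t_2(v)$, $Q$ are real, and $\overline{S_1}=-2S_2$. There is a constant $\nu\neq0$ such that
$$
\bar\sigma=2\nu y,\qquad\overline{t_4(1)}=12\nu\,t_2(\omega).
$$
\end{lemma}

To see this, let $\Theta^{pq,p'q'}$ be the restriction to the diagonal of the component of $\Theta$ in $\rH^{p,q}\otimes\rH^{p',q'}$. Since $\Theta$ is real, the conjugate of $\Theta^{pq,p'q'}$ is $\Theta^{qp,q'p'}$. By (\ref{kappa}) and (\ref{theta}),
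$$
\Theta^{20,02}=\Theta^{02,20}=\tfrac12\sigma y,\qquad\Theta^{22,00}=\tfrac12t_2(v),\qquad\Theta^{11,11}=-Q,
$$
$$
\Theta^{21,01}=\tfrac12S_1,\qquad\Theta^{12,10}=\sum_at_1(\eta^a)t_1(\xi_a)=-S_2.
$$
This proves the first sentence. By Corollary \ref{gen}, $\overline{u(1)}=\nu\,u(\omega)$ for some $\nu\neq0$. The components of type $(0,2)$ and $(2,4)$ of this equality give the second sentence.

\begin{lemma}\label{values}
One has
\begin{equation}\label{lt4}
\Lambda t_4(1)=4Q+8S_1+8S_2+\Bigl(8-\frac{24}N\Bigr)t_2(v)+\Bigl(8+\frac{12}N\Bigr)\sigma y
\end{equation}
and
\begin{align*}
\Lambda t_2(\omega)&=\Bigl(2+\frac2N\Bigr)y^2,&\Lambda(\sigma y)&=(2N-4)y,\\
\Lambda t_2(v)&=(4N-2)y+2P,&\Lambda Q&=2(b_2-1)y,\\
\Lambda S_1&=\Bigl(4-\frac4N\Bigr)P,&\Lambda S_2&=-2b_1y-\frac2NP.
\end{align*}
\end{lemma}

Let us verify these formulas. Recall that $t_0$ vanishes on $\sH^0$ and $\sH^1$, and that $t_1(1)=0$. By (\ref{kappa}),
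$$
\sum_it_2(h_i)t_0(h^i)=\sum_it_0(h_i)t_2(h^i)=\sigma y+t_2(v)+S_1,\qquad\sum_it_1(h_i)t_1(h^i)=Q+2S_2.
$$
So (\ref{cut}) with $k=4$ and $h=1$ gives (\ref{lt4}).

For $k=2$, formula (\ref{cut}) becomes
$$
\Lambda t_2(h)=2\Bigl(t_0(h)y+t_0(vh)+\sum_at_0(h\xi_a)t_0(\eta^a)\Bigr)+\frac2N\bigl(y\,t_0(h)-2t_0(vh)\bigr).
$$
Taking $h=\omega$ and $h=v$ we get $\Lambda t_2(\omega)$ and $\Lambda t_2(v)$. For $h=\xi\in\sH^1$ the sum over $a$ equals $\sum_a(\int v\xi\xi_a)\,t_0(\eta^a)=t_0(v\xi)$. Hence $\Lambda t_2(\xi)=(4-4/N)\,t_0(v\xi)$. As $\Lambda$ is linear over $\rH^{0,\bullet}$, this gives $\Lambda S_1$. The same linearity and (\ref{sl2}) give $\Lambda(\sigma y)$.

Finally, $\Lambda$ kills every class $t_1(h)$. By (\ref{join}),
$$
\Gamma(t_1(w),t_1(w'))=\Bigl(\int ww'-\frac1N\int vw\int vw'\Bigr)y\qquad(w,w'\in\sH^2),
$$
$$
\Gamma(t_1(\xi_a),t_1(\eta^a))=-y-\frac1N\,t_0(v\xi_a)t_0(\eta^a).
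$$
In the last line we used $\xi_a\eta^a=-\omega$. Now (\ref{leibniz}) gives $\Lambda Q$ and $\Lambda S_2$. The lemma is proved.

\medskip

We can now evaluate both sides of the equality $\Lambda\overline\Lambda\,t_4(1)=\overline\Lambda\Lambda\,t_4(1)$. By the two lemmas, $\sigma=2\bar\nu\bar y$ and
$$
\overline\Lambda\,t_4(1)=12\bar\nu\Bigl(2+\frac2N\Bigr)\bar y^2=12\Bigl(1+\frac1N\Bigr)\sigma\bar y.
$$
Since $\bar y$ is a constant multiple of $\sigma$, formula (\ref{sl2}) gives $\Lambda(\sigma\bar y)=4N\bar y$. Thus
\begin{equation}\label{left}
\Lambda\overline\Lambda\,t_4(1)=(48N+48)\,\bar y.
\end{equation}

On the other hand, the conjugate of (\ref{lt4}) is
$$
4Q-4S_1-16S_2+\Bigl(8-\frac{24}N\Bigr)t_2(v)+\Bigl(8+\frac{12}N\Bigr)\sigma y.
$$
Apply $\Lambda$ to this class. The coefficient of $P$ is
$$
-4\Bigl(4-\frac4N\Bigr)+\frac{32}N+2\Bigl(8-\frac{24}N\Bigr)=0.
$$
The coefficient of $y$ is
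$$
8(b_2-1)+32b_1+\Bigl(8-\frac{24}N\Bigr)(4N-2)+\Bigl(8+\frac{12}N\Bigr)(2N-4)=8b_2+32b_1+48N-128.
$$
Conjugating back, we get
\begin{equation}\label{right}
\overline\Lambda\Lambda\,t_4(1)=(8b_2+32b_1+48N-128)\,\bar y.
\end{equation}
The difference of (\ref{right}) and (\ref{left}) is $8(b_2+4b_1-22)\,\bar y$. It vanishes by Lemma \ref{commute}, and $y\neq0$ by Corollary \ref{gen}. Theorem \ref{main} is proved.

\subsection{The odd part}\label{odd}
If $b_1=0$, then $\sH=\C\oplus\sH^2\oplus\C\omega$, and the product is given by a non-degenerate quadratic form on a space of dimension $22$. This is the cohomology algebra of a K3 surface. The next statement therefore completes the proof of Theorem 1.

\begin{proposition}\label{ab}
If $b_1>0$, then $b_1=4$ and $\sH$ is the exterior algebra on $\sH^1$.
\end{proposition}

We will use a standard fact about Clifford modules. Let operators $x_1,\ldots,x_r$ and $\partial_1,\ldots,\partial_r$ on a vector space $W$ satisfy the canonical anticommutation relations. Then
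\begin{equation}\label{clifford}
W={\textstyle\bigwedge}(x_1,\ldots,x_r)\otimes\bigcap_a\ker\partial_a.
\end{equation}

For $\xi\in\sH^1$ consider the following odd operators on $\rH^\bullet(M,\C)$:
$$
\iota_\xi=\Gamma(t_1(\xi),-)=\tfrac12[\Lambda,t_1(\xi)],\qquad\nabla_\xi=\iota_\xi+\frac1N\,t_0(v\xi).
$$
The first is a derivation of bidegree $(-1,0)$. The second differs from it by the multiplication with a class of type $(0,1)$. Formula (\ref{join}) with $k=1$ says that
$$
\nabla_\xi u(h)=u(\xi h).
$$
By Corollary \ref{gen}, there are operators $\xi^\dagger$ of degree $-1$ on $\sH$ such that
\begin{equation}\label{dagger}
\overline{\nabla_\xi}\,u(h)=u(\xi^\dagger h).
\end{equation}
They anticommute with one another, because the multiplications by elements of $\sH^1$ do.

We claim that the anticommutator of $\nabla_\xi$ and $\overline{\nabla_\zeta}$ is a scalar for all $\xi,\zeta\in\sH^1$. The operator $\iota_\xi$ is built from $\Lambda$ and a class of type $(1,0)$. The operator $\overline{\iota_\zeta}$ is built from $\overline\Lambda$ and a class of type $(0,1)$. By Lemma \ref{commute} and the linearity of $\Lambda$ over $\rH^{0,\bullet}$, the ingredients of the first supercommute with those of the second. So $\iota_\xi$ and $\overline{\iota_\zeta}$ anticommute. The two multiplication operators anticommute as well. Each of the two remaining terms is the multiplication with a class of type $(0,0)$. This proves the claim.

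Evaluating on $1\in\sH$, we find that on $\sH$
$$
\xi\zeta^\dagger+\zeta^\dagger\xi=\zeta^\dagger(\xi)\in\sH^0=\C.
$$
This pairing between $\xi$ and $\zeta$ is non-degenerate. Indeed, suppose $\zeta^\dagger(\xi)=0$ for all $\zeta$, and write $\overline{u(\xi)}=u(\eta)$ with $\eta\in\sH^3$. Conjugating (\ref{dagger}), we get $\zeta\eta=0$ for all $\zeta\in\sH^1$. Hence $\eta=0$ and $\xi=0$.

Thus (\ref{clifford}) applies, and $\sH$ is a free graded module over $\bigwedge\sH^1$. If $b_1>0$, it follows that the Euler characteristic $2-2b_1+b_2$ of $\sH$ is zero. Together with Theorem \ref{main}, this gives $b_1=4$ and $b_2=6$. Then $\dim\sH=16$, so $\sH=\bigwedge\sH^1$. The proposition is proved.

\medskip

The argument also shows that, in this case, the operators $\xi^\dagger$ are exactly the contractions of $\bigwedge\sH^1$ with the linear forms on $\sH^1$.

\medskip
\section{Cohomology of the moduli spaces}\label{cohom}

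Let $R$ be the free graded commutative algebra on symbols $t_k(h)$, linear in $h\in\sH^d$. Here $k+d\geq2$ and $(k,d)\neq(0,2)$, and the symbol has bidegree $(k,k+d-2)$. For the excluded pairs we read $t_k(h)$ as $0$ or as the number $\int vh$, as in Section \ref{atiyah}. By Corollary \ref{gen}, we have a surjection of bigraded algebras
$$
\pi:R\to\rH^\bullet(M,\C).
$$

\begin{theorem}\label{universal}
The kernel of $\pi$ depends only on the triple $(\sH,\int,v)$.
\end{theorem}

Note first that the triple determines $N$ and $n$. By Poincar\'e duality, it is enough to determine the kernel in bidegree $(2n,2n)$.

Formulas (\ref{leibniz}), (\ref{cut}) and (\ref{join}) define a second order differential operator $\widetilde\Lambda$ on $R$. It depends only on the triple, and $\pi\widetilde\Lambda=\Lambda\pi$. By (\ref{sl2}), the map $\Lambda^n:\rH^{2n,2n}\to\rH^{0,2n}$ is bijective. So an element $f\in R^{2n,2n}$ lies in $\ker\pi$ if and only if $\widetilde\Lambda^nf$ does. It remains to determine the hyperplane
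$$
J=\ker(\pi:R^{0,2n}\to\rH^{0,2n}).
$$

If $A$ is of K3 type, then $R^{0,2n}=\C y^n$, and hence $J=0$.

Let $A$ be of abelian type. Then $R^{0,\bullet}=\bigwedge t_0(\sH^3)\otimes\C[y]$. For a linear form $\phi$ on $\sH^1$, let $i_\phi$ be the contraction on $\sH=\bigwedge\sH^1$. Let $\partial_\phi$ be the odd derivation of $R^{0,\bullet}$ defined by $\partial_\phi t_0(h)=t_0(i_\phi h)$. The part of type $(0,\bullet)$ of (\ref{dagger}) reads $\overline{\iota_\xi}\,t_0(h)=t_0(\xi^\dagger h)$. So every $\partial_\phi$ descends to $\rH^{0,\bullet}$. Since $\rH^{0,2n+1}=0$, we get
\begin{equation}\label{J}
\sum_\phi\partial_\phi(R^{0,2n+1})\subset J.
\end{equation}

The derivations $\partial_\phi$ anticommute with one another. The anticommutator of $\partial_\phi$ with $t_0(\eta)$, $\eta\in\sH^3$, is $\int v\,i_\phi\eta$. This is a perfect pairing, because $v^2\neq0$. By (\ref{clifford}), $R^{0,\bullet}=\bigwedge t_0(\sH^3)\otimes R'$, where $R'$ has the same graded dimension as $\C[y]$. The quotient of $R^{0,\bullet}$ by the images of the $\partial_\phi$ is $\bigwedge^4t_0(\sH^3)\otimes R'$. It is one-dimensional in degree $2n\geq4$. Hence (\ref{J}) is an equality, and Theorem \ref{universal} is proved.

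\medskip

Let us deduce Theorem 2. The variety $M'$ parametrizes torsion free sheaves of rank one on $S$. It is a compact moduli space of dimension $2n$ for a CY2 algebra whose perfect derived category is $D^b(S)$. This algebra has the same type as $A$.

The triple $(\sH,\int,v)$ is determined up to isomorphism by the type and by $N\neq0$. For K3 type this is Witt's theorem over $\C$. For abelian type, $v$ is a non-degenerate element of $\bigwedge^2\C^4$. All such elements are equivalent, and $\int$ is fixed by $\int v^2=N$.

Theorem \ref{universal} now gives an isomorphism of bigraded algebras $\rH^\bullet(M,\C)\simeq\rH^\bullet(M',\C)$ which matches the tautological classes. It matches the Chern classes, because $2-\ch(T_M)$ is the restriction of (\ref{theta}) to the diagonal.

Consequently, the Chern numbers of $M$ and $M'$ differ by a common non-zero factor. For abelian type those of $M'$ vanish, and so do those of $M$. For K3 type the top Chern number of each space is its Euler characteristic. These two numbers are equal and non-zero, so the factor is $1$. Theorem 2 is proved.

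\medskip
\section{Stability conditions}\label{stab}

\subsection{Definitions}
Let $\cN$ be the quotient of $K_0(\per A)$ by the kernel of the Euler form $\chi$. It is a lattice of finite rank, and $\chi$ is symmetric and non-degenerate on it. We consider stability conditions $(Z,\cP)$ on $\per A$ \cite{Br2} whose central charge factors through $\cN$ and which have the support property. So only finitely many classes of semistable objects have $|Z|$ below a given bound.

The stability condition is {\it generic} if $Z(w)$ and $Z(w')$ are linearly independent over $\R$ whenever $w,w'\in\cN$ are linearly independent. This holds at a very general point of any open subset of the space of stability conditions.

The stability condition {\it has proper moduli} if the semistable objects of any given class and phase form an open substack of finite type in the stack of objects \cite{TV}, and this substack has a proper good moduli space. See \cite{AHH,BLM} for this property.

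By a {\it heart} we mean one of the abelian categories $\cP(\varphi,\varphi+1]$. The {\it mass} of an object is the sum of $|Z|$ over its stable factors. The masses form a closed discrete subset of $\R$. For a stable object $S$, the number $\chi(S,S)=2-\dim\Ext^1(S,S)$ is even, by Serre duality.

\subsection{Existence of a compact moduli space}

\begin{proposition}\label{nonrigid}
Every generic stability condition on $\per A$ has a stable object $S$ with $\chi(S,S)\leq0$.
\end{proposition}

Assume the contrary. Then $\chi(S,S)=2$ for every stable $S$. By genericity, two stable objects $S,S'$ of the same phase have proportional, and hence equal, classes. So $\chi(S,S')=2$. By Serre duality there is a non-zero morphism between $S$ and $S'$ in one of the two directions, and they are isomorphic.

We first show that $\chi(F,F)>0$ for every non-zero object $F$ of a heart. If not, choose a counterexample of the smallest mass. Let $S_1,\ldots,S_r$ be its stable factors, with repetitions. Since $\sum_{i,l}\chi(S_i,S_l)\leq0$, there are two factors, say $S_1$ and $S_2$, with $\chi(S_1,S_2)<0$. Their phases differ, and we may assume that the phase of $S_1$ is the smaller one. The $\Ext$ groups between objects of a heart lie in degrees $0,1,2$. So there is a non-split extension
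$$
0\to S_1\to G\to S_2\to0.
$$

The Harder-Narasimhan polygon of $G$ lies in the triangle with vertices $0$, $Z(S_2)$, $Z(G)$. If it were the whole triangle, $G$ would have a semistable subobject of charge $Z(S_2)$. This subobject would map isomorphically onto $S_2$ and split the extension. Hence the mass of $G$ is less than $|Z(S_1)|+|Z(S_2)|$. The object $G\oplus S_3\oplus\cdots\oplus S_r$ has the class of $F$ and a smaller mass, which is a contradiction.

Now let $S,S'$ be stable objects whose phases do not differ by an integer. Then $S\oplus S'[m]$ lies in some heart for two consecutive values of $m$. Thus $4\pm2\chi(S,S')>0$. So $|\chi(S,S')|\leq2$ for any two stable objects. The classes of stable objects span $\cN$, and $\chi$ is non-degenerate. Therefore there are only finitely many such classes, and only finitely many stable objects up to shift.

It follows that some heart has finite length and finitely many simple objects. Let $T$ be their direct sum and $B=\RHom(T,T)$. Then $\per B\simeq\per A$, the cohomology of $B$ vanishes in negative degrees, and $\rH^0(B)$ is a product of copies of $\C$. Such a DG algebra has a module whose total cohomology is one-dimensional \cite{KN}. This module is perfect, since $B$ is smooth.

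We obtain a non-zero object $F$ with $\RHom(T,F)$ concentrated in degree $0$. By Serre duality, $\RHom(F,T)$ is concentrated in degree $2$. Consider the cohomology objects of $F$ with respect to the heart. The first fact puts the lowest of them in degree $0$. The second puts the highest in degree $-2$. This contradiction proves the proposition.

\medskip

Let us finish the proof of Theorem 3. Take $S$ as in Proposition \ref{nonrigid}. Among the classes of non-zero semistable objects with the phase of $S$, choose a class $w$ with the smallest $|Z(w)|$. Then every semistable object of class $w$ and of this phase is stable. By genericity, $w$ is proportional to the class of $S$, so $\chi(w,w)\leq0$.

The stack of these objects is a $\mathbb{G}_m$-gerbe over a proper algebraic space. Let $M$ be a connected component of this space. Conditions (M1) and (M2) hold, and the tangent spaces of $M$ have dimension $2-\chi(w,w)\geq2$.

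It remains to check that $M$ is smooth. Let $F$ be a deformation of one of our objects over a local Artin algebra $C$. The minimal model of $\RHom(F,F)$ is a complex $C\to C^m\to C$ in degrees $0,1,2$. Its first differential is zero, because the identity of $F$ is a cycle. The second is zero by Serre duality. So $\Ext^1(F,F)$ is free over $C$ and commutes with base change, and $M$ is smooth by the $T^1$-lifting criterion \cite{Kaw}. In particular, the class of the gerbe is torsion, and the universal family is a twisted family on $M$. Thus $M$ is a compact moduli space.

\medskip
\appendix
\section{Proof of Proposition \ref{diag}}\label{app}

Let $\Delta\subset M\times M$ be the diagonal. By (M1) and Serre duality, the restriction of $K[1]$ to the complement of $\Delta$ is a vector bundle of rank $2n-2$. By (\ref{norm}), the restriction of $-\Theta$ is the Chern character of this bundle, twisted by a rational class of degree two. Hence $c_m$ vanishes on the complement of $\Delta$ for $m>2n-2$. Since $\Delta$ is connected of codimension $2n$, we get $c_{2n-1}=0$ and $c_{2n}=r[\Delta]$ for some $r\in\Q$.

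To find $r$, restrict $K$ to $x\times M$. Near $x$ the restriction has a minimal model
$$
\cO\xrightarrow{\ d_0\ }\cO^{2n}\xrightarrow{\ d_1\ }\cO
$$
in degrees $0,1,2$. The linear parts of $d_0$ and $d_1$ are given by composition with the Kodaira-Spencer classes. By (M2) and Serre duality, the entries of each of the two maps generate the maximal ideal of $x$.

Blow up $x$, and let $Y\simeq\mathbf{P}^{2n-1}$ be the exceptional divisor. After dividing by a local equation of $Y$, the map $d_0$ becomes the inclusion of a subbundle and $d_1$ becomes a surjection. So the pulled back complex has two cohomology sheaves. The one in degree $2$ is $\cO_Y$. The one in degree $1$ has a subsheaf $\cO_Y(Y)$, and the quotient is a vector bundle of rank $2n-2$.

Let $\gamma$ be the total Chern class of this bundle twisted by $-\lambda$. The pull-back of $\lambda$ has zero product with $Y$. Therefore the pull-back of $\sum_mc_m$ is
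$$
\gamma\,(1+Y)(1-Y)=\gamma\,(1-Y^2).
$$
This class restricts to $1$ on $Y$. If $z$ is the hyperplane class of $Y$, then $Y|_Y=-z$ and $\gamma|_Y=(1-z^2)^{-1}$. Since $\gamma_{2n}=0$, we conclude that
$$
r=-\deg(\gamma_{2n-2}\,Y^2)=\deg(z^{2n-1})=1.
$$

\end{document}
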